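\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\slk}{\mathrm{sl}}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\cl}{c^{\mathrm{link}}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{Knot filtered embedded contact homology of transverse knots in the tight contact 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
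\maketitle

\begin{abstract}
Hutchings computed knot filtered embedded contact homology for the standard transverse unknot. Nelson and Weiler computed it for the positive torus knots $T(p,q)$ with rotation number $pq$, and in a bounded range of degrees for slightly larger rotation numbers. We compute it for every transverse knot in the tight 3-sphere, every positive rotation number, and every degree and filtration level. The answer is an explicit sum of shifted knot Floer groups, in which the rotation number acts as a surgery slope. We also determine the ECH linking spectrum exactly.
\end{abstract}

\tableofcontents

\section{Introduction}

An elliptic Reeb orbit filters embedded contact homology (ECH) by linking number. Hutchings \cite{HuMAC} showed that the filtered homology depends only on the transverse knot and its rotation number, and he computed it for the standard unknot. Weiler \cite{We} treated Hopf links in lens spaces. The first nontrivial knots were reached by Nelson and Weiler, who computed the invariant for the standard transverse $T(2,q)$ in \cite{NW1} and for $T(p,q)$ in \cite{NW2}. They perturb a Seifert fibration, which ties the rotation number to $pq$. For rotation number $pq+\delta$ their answer holds only up to a threshold depending on $\delta$.

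In \cite[\S1.1]{NW1} they report J.~Rasmussen's observation that their answer matches a filtration on knot Floer homology. They leave open whether this persists for other knots, and what the rotation number means in Heegaard Floer theory. We answer both questions for all positive rotation numbers.

\subsection{Overview of ECH and knot Floer homology}\label{ss:overview}

All coefficients are $\Z/2$. For a nondegenerate contact form $\lambda$ and a generic $\lambda$-compatible $J$, the ECH complex is generated by the admissible Reeb currents. The differential counts $J$-holomorphic currents of ECH index $I=1$, and the map $U$ counts currents with $I=2$ through a base point; see \cite{lecture}. The homology $ECH_*(S^3,\xi_{std})$ has one generator $\zeta_k$ in each degree $2k\ge0$, and $U\zeta_{k+1}=\zeta_k$.

Let $b$ be a transverse knot in $(S^3,\xi_{std})$, realized as an elliptic orbit with irrational rotation number $\theta$ in the Seifert framing. If $\alpha$ does not contain $b$, set
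\[
\F_b(b^m\alpha)=m\theta+\ell(\alpha,b),
\]
where $\ell$ denotes linking number. The generators with $\F_b\le K$ span a subcomplex. Its homology $ECH_*^{\F_b\le K}(S^3,\xi_{std},b,\theta)$ is independent of $\lambda$ and $J$ \cite[Thm.~5.3]{HuMAC}. The \emph{linking spectrum} $\cl_k(b,\theta)$ is the infimum of those $K$ for which $\zeta_k$ is in the image of this group \cite{NW2}.

For rational $\theta$ one takes the direct limit, under cobordism maps, over irrational rotation numbers decreasing to $\theta$ \cite[\S7.4]{NW1}. If $K$ lies in the discrete set $\Z+\theta\Z$, we take this limit at a level slightly above $K$. Thus generators whose filtration tends to $K$ are counted, as they are in the computations of \cite{NW1,NW2}.

We next recall some invariants of the smooth knot $b$ \cite{OS04,Ras,OS11,NiWu}. Let $g$ be its genus and $\Delta_b$ its symmetrized Alexander polynomial. The complex $CFK^\infty(b)$ has quotients $A_s^+=\{\max(i,j-s)\ge0\}$ for $s\in\Z$. Write $\T_d$ for the tower $(\Z/2)[U^{-1}]$ with lowest degree $d$. Then
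\[
H_*(A_s^+)\cong\T_{-2V_s}\oplus A_s^{red},
\]
where $A_s^{red}$ is finite dimensional, $0\le V_{s+1}\le V_s$, and $V_{-s}=V_s+s$. There are surjections $v_s,h_s:H_*(A_s^+)\to HF^+(S^3)=\T_0$ of degrees $0$ and $-2s$. The first is an isomorphism for $s\ge g$, and the second for $s\le-g$. Define
\[
\K_d(b,s):=(\ker v_s)_{-d-2}.
\]
This is the sum of a regraded $A_s^{red}$ and one copy of $\Z/2$ in each degree $0,2,\dots,2V_s-2$. Since $\ker v_s$ is the homology of the region $\{i<0,\ j\ge s\}$, we have
\begin{equation}\label{eq:chi}
\sum_s\chi(\K_*(b,s))\,z^{-s}=\frac{z\,\Delta_b(z)}{(1-z)^2}.
\end{equation}

\subsection{Main results, organization, and future directions}

\begin{theorem}\label{thm:main}
Let $b$ be any transverse knot in $(S^3,\xi_{std})$, with self-linking number $\slk$. Let $\theta>0$ and $K$ be real numbers. For $m\ge0$ set
\[
s_m=\frac{\slk-1}{2}-\fl{K-m\theta},\qquad P_m=-(s_0+\dots+s_{m-1}).
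\]
Then in every degree $d$,
\[
ECH_d^{\F_b\le K}(S^3,\xi_{std},b,\theta)\cong\bigoplus_{m\ge0}\K_{d-2P_m}(b,s_m).
\]
Moreover, $\cl_k(b,\theta)\le K$ if and only if $k<\max_{m\ge0}(P_m+V_{s_m})$.
\end{theorem}

The sum is finite because $s_m\to\infty$. Up to regrading, it is the homology of one half of the Ozsv\'ath--Szab\'o mapping cone for surgery of slope $\theta$, an expression which makes sense for irrational $\theta$ too. In particular these groups depend on $b$ only through its smooth knot type and self-linking number.

For a positive L-space knot, define $S\subset\Z_{\ge0}$ by $z^g\Delta_b(z)/(1-z)=\sum_{j\in S}z^j$. For $T(p,q)$ this is the semigroup generated by $p$ and $q$. Let $N_k(S;\theta)$, $k\ge0$, list the numbers $j+m\theta$ with $j\in S$ and $m\ge0$ in increasing order, with multiplicity.

\begin{corollary}\label{cor:torus}
Let $b$ be a positive L-space knot with $\slk=2g-1$, such as the standard transverse $T(p,q)$. For all $\theta>0$ its knot filtered ECH vanishes in odd degrees, and
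\[
\dim ECH_{2k}^{\F_b\le K}(S^3,\xi_{std},b,\theta)=\#\big\{m\ge0\ :\ 0\le k-P_m<\#(S\cap[0,K-m\theta])\big\}.
\]
If $\theta\ge2g-1$, then for all $k\ge0$ and all $K$,
\[
ECH_{2k}^{\F_b\le K}(S^3,\xi_{std},b,\theta)=\begin{cases}\Z/2&K\ge N_k(S;\theta),\\0&\text{otherwise,}\end{cases}
\]
and the groups vanish in negative degrees. If $0<\theta<2g-1$, then the group in degree $2g-2$ has dimension at least two for some $K$.
\end{corollary}

For $T(p,q)$ we have $N_k(S;pq)=N_k(p,q)$, the sequence of nonnegative integer combinations of $p$ and $q$. Taking $\theta=pq$ and $\theta=pq+\delta$ recovers the computations of \cite{NW1,NW2} and removes their thresholds. The same pattern continues exactly as long as $\theta\ge pq-p-q$.

\begin{corollary}\label{cor:spectrum}
For every transverse knot $b$ and every $\theta>0$,
\[
\#\{k:\cl_k(b,\theta)\le K\}=\#\Big\{k:N_k(1,\theta)+\tfrac{\slk+1}{2}\le K\Big\}+\max_{m\ge0}V_{|s_m|}.
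\]
In particular, $N_{k-V_0}(1,\theta)\le\cl_k(b,\theta)-\frac{\slk+1}{2}\le N_k(1,\theta)$ for $k\ge V_0$.
\end{corollary}

For $\theta>0$ this exact formula implies the limit $\cl_k(b,\theta)^2/2k\to\theta$ conjectured in \cite{NW2}.

\subsubsection*{Reeb dynamics and the ECH index}
Reeb orbits can link $b$ negatively, so $\F_b$ need not be bounded below. In \S\ref{s:dyn} we obtain finite complexes by adding a second filtration from a braid axis. After the index computations of \S\ref{s:index}, we show in \S\ref{s:sutured} that the associated graded homology vanishes for very negative linking numbers, and lies in high degrees for large ones. The input is the finite dimensionality of sutured ECH \cite{CGHs}.

\subsubsection*{Surgery and cabling}
In \S\ref{s:large} we treat large $\theta$. The symplectizations of $S^3$ and of a large surgery on $b$ are biholomorphic away from the cylinders over the cores. In low degrees this identifies the quotient by $\{\F_b\le K\}$ with the ECH complex of the surgery. In \S\ref{s:cable} we reduce an arbitrary $\theta$ to this case by replacing $b$ with a cable of slope close to $\theta$. The proofs are completed in \S\ref{s:spectral}.

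\begin{remark}[Comparison with knot embedded contact homology]
The case of large $\theta$ is close to the knot homology $ECK$ of \cite{CGHH,CGH0,Sp}. Its hat version was identified with $\widehat{HFK}$ in \cite{CGHs}, and Brown \cite{Br} proved a large negative surgery formula for it. Our \S\ref{s:large} is modeled on the large surgery formulas of \cite{OS04,Ras,Br}.
\end{remark}

\begin{remark}[Future directions]
We do not treat $\theta\le0$, although we expect the same formula for $\theta<0$. Our isomorphisms are of graded vector spaces. We determine the rank of the map to $ECH_*(S^3)$, but not the maps between finite filtration levels.
\end{remark}

\section{From braids to filtrations}\label{s:dyn}

In this section we construct our contact forms and the filtrations they carry.

\subsection{Toric neighborhoods and walls}

Near a transverse knot $b$ we use Seifert framed coordinates $(t,\rho,\vartheta)$. Here $t,\vartheta\in\R/\Z$, and $\rho\ge0$ is proportional to the square of the radius. A curve homologous to $c\,\partial_t+a\,\partial_\vartheta$ has \emph{type} $(c,a)$ and \emph{winding number} $c$.

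A form $f(\rho)\,dt+\rho\,d\vartheta$ with $f>0$ is called \emph{toric}, of \emph{slope} $-f'$. If the slope is positive then the form is contact, and its Reeb field $R$ is a positive multiple of $\partial_t-f'\partial_\vartheta$. We can therefore replace the slope by any positive function without changing the form near the boundary. By Gray's theorem this preserves the contact structure up to an isotopy fixing $b$.

A \emph{wall} is a layer $\rho_1<\rho<\rho_2$ on which the slope is an irrational constant $\phi$. It contains no Reeb orbit, so every Reeb current splits as $\alpha_{in}\alpha_{out}$. The next lemma is a form of the blocking lemma of \cite[\S5]{CGH0}.

\begin{lemma}\label{lem:wall}
Set $\F(\alpha)=\phi\wind(\alpha_{in})+\ell(\alpha_{out},b)$. If $\mathcal C$ is a holomorphic current from $\alpha$ to $\beta$, then $\F(\alpha)\ge\F(\beta)$, with equality exactly when $\mathcal C$ misses the wall.
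\end{lemma}

\begin{proof}
Let $\chi(\rho)\ge0$ have integral one and be positive exactly on the wall. There $d\lambda=d\rho\wedge(d\vartheta-\phi\,dt)$. So $\chi\,d\lambda$ has a primitive equal to $\phi\,dt$ inside the wall and to a closed extension of $d\vartheta$ outside it. By Stokes' theorem, $\F(\alpha)-\F(\beta)=\int_{\mathcal C}\chi\,d\lambda$. Finally, $d\lambda$ is nonnegative on $\mathcal C$, and it vanishes on an open subset of a component only if that component is a trivial cylinder.
\end{proof}

The same proof gives a filtration on any manifold where $\chi\,d\lambda$ is exact. If the slope equals $\phi$ all the way to the core, then $\F=\F_b$. In that case every nontrivial curve leaves the solid torus, so we may prescribe $J$ there and make it generic by perturbing elsewhere.

Now fix several walls, around one or more knots. Since the slopes are irrational, the values of the filtrations determine the homology class of the part of a generator in each complementary region. Hence they determine the linking numbers between these parts. A current of index one has only one nontrivial component. It follows that the associated graded complex is a direct sum of tensor products of complexes, one for each region, up to shifts in degree. We call the summands \emph{pieces}. We will repeatedly use the following consequence of long exact sequences and direct limits.

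\begin{quote}
$(*)$ Suppose that some nonnegative combination of the filtrations is \emph{proper}, meaning that finitely many generators lie below each level. If a subquotient spanned by generators has homology in degree $d$, then so does one of its pieces.
\end{quote}

\subsection{A braid axis}

\begin{lemma}\label{lem:braid}
After a transverse isotopy, $b$ is a Reeb orbit of a nondegenerate contact form $\lambda_*$ for $\xi_{std}$ which is compatible with a disk open book, with binding $u\ne b$. We may take $\lambda_*$ to be toric, with constant positive irrational slopes, on solid tori $W_b$ and $W_u$ around $b$ and $u$.
\end{lemma}

\begin{proof}
By Bennequin \cite{Be}, we may take $b$ to be a closed braid in a thin tube around one orbit of an irrational ellipsoid. Let $u$ be the other orbit. In the tube, replace the linear function $f$ by a time dependent Hamiltonian $f_t$ which equals $f$ near the boundary, and whose flow traces out the braid and moves a small disk around each strand rigidly. Shrinking the tube by a dilation makes $f_t-f$ small in $C^1$. The linear interpolation then consists of contact forms transverse to $b$, so Gray's theorem applies. Near $b$ the flow is a rotation whose angle we are free to choose, so the form is toric in suitable coordinates. Finally, perturb away from $b\cup u$ to achieve nondegeneracy.
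\end{proof}

Let $E$ be the closure of $S^3\setminus(W_b\cup W_u)$, let $\nu=\ell(b,u)>0$, and let $\phi_*$ be the slope on $W_b$. Call a nondegenerate form \emph{adapted} if it equals $\lambda_*$ near $E$, and on $W_b$ and $W_u$ is a small perturbation of a toric form of positive slope. We require constant irrational slopes $\phi$ near $b$ and $\psi$ near $u$. Perturbations are always supported away from these cores and from the walls in use.

For a Reeb current $\alpha$ not containing $b$, write
\[
n(\alpha)=\ell(\alpha,b),\qquad x(\alpha)=\F_u(\alpha)\ge0,\qquad w(\alpha)=n(\alpha)+Mx(\alpha).
\]
For orbits in $E$, the number $x$ is comparable to the action, and $|n|$ is at most a constant times the action. We fix the integer $M\ge1$ so that $|n|\le Mx/2$ on these orbits. Orbits in $W_b$ and $W_u$ have $n,x>0$. Thus the \emph{weight} $w$ is positive on every orbit, and bounded weight implies bounded action.

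\begin{definition}
For $n\in\Z$ and $x\in\R$, let $G_{n,x}(\phi,\psi)$ be the homology of the subquotient on which $(\F_b,\F_u)=(n,x)$, graded by $I$. Its generators do not contain $b$.
\end{definition}

\begin{lemma}\label{lem:inv}
The group $G_{n,x}(\phi,\psi)$ is the same for all adapted forms with rotation numbers $\phi,\psi$ and all generic $J$.
\end{lemma}

\begin{proof}
The proof of \cite[Thm.~5.3]{HuMAC} compares two forms by chain maps and homotopies which count broken holomorphic currents \cite[Prop.~6.2]{HuMAC}. These preserve $\F_b$ whenever $\R\times b$ is holomorphic in the cobordism. That is a condition on $J$ along $\R\times b$ only, so we can impose it along $\R\times u$ as well. The maps and homotopies then preserve both filtrations and descend to the subquotient.
\end{proof}

\section{Generalities regarding the ECH index}\label{s:index}

Let $(Y,\xi)$ be a contact rational homology sphere, and let $\ell$ denote rational linking number. Choose a section of $\xi$ whose zero set $Z$ misses $\alpha$, and let $\tau$ be the framing it induces on $\alpha$. Set
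\begin{equation}\label{eq:I}
I(\alpha)=\ell(\alpha,Z)+\ell_\tau(\alpha,\alpha)+CZ^I_\tau(\alpha)\in\Q.
\end{equation}
The first two terms are $c_\tau$ and $Q_\tau$ of a rational chain bounded by $\alpha$. So $I(\alpha)-I(\beta)$ is the ECH index whenever $[\alpha]=[\beta]$. If $\alpha$ and $\beta$ are disjoint then
\begin{equation}\label{eq:add}
I(\alpha\beta)=I(\alpha)+I(\beta)+2\ell(\alpha,\beta).
\end{equation}

\subsection{The index in a toric neighborhood}

Near $b\subset S^3$ use a radial section. Then $Z=b\cup Z_0$ with $\ell(b,Z_0)=-\slk$, and $\tau$ is the framing by the tori $\rho=\mathrm{const}$. A transverse curve of type $(c,a)$ on such a torus has
\begin{equation}\label{eq:type}
c_\tau=a-c\,\slk,\qquad Q_\tau=ac.
\end{equation}
Its self-linking number is therefore $c\,\slk+(c-1)a$. The next estimate is a crude form of the lattice count in \cite{HS}.

\begin{lemma}\label{lem:toric}
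Suppose that on a solid torus around $b$ the slope is a positive nondecreasing function of $\rho$, equal to $\phi\notin\Q$ near $b$. Make the usual Morse--Bott perturbation, which replaces each circle of orbits below a given action by two orbits. Let $\gamma$ be a generator in the solid torus below that action, with $\wind(\gamma)=c$ and $\F_b(\gamma)=a$. Then
\[
I(\gamma)\ge ac+a-(\slk+1)c.
\]
\end{lemma}

\begin{proof}
Write $\gamma=\prod\gamma_i$, where $\gamma_0=b^m$ and the other factors are embedded orbits of types $(c_i,a_i)$, possibly repeated. Put $(c_0,a_0)=(m,m\phi)$. Then
\begin{equation}\label{eq:bm}
I(b^m)=-m\,\slk+\sum_{i=1}^m(2\fl{i\phi}+1)\ge a_0c_0+a_0-(\slk+1)c_0.
\end{equation}
Each other factor contributes the two terms in \eqref{eq:type} and a Conley--Zehnder term which is at least $-1\ge-c_i$. If $\gamma_i$ lies at least as far from $b$ as $\gamma_j$, their linking term is $2a_ic_j\ge a_ic_j+a_jc_i$. Summing gives the result.
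\end{proof}

\subsection{Absolute gradings}

Colin, Ghiggini and Honda \cite{CGH} constructed a $U$-equivariant isomorphism
\begin{equation}\label{eq:CGH}
ECH(Y,\xi,\Gamma)\cong HF^+(-Y,\mathfrak s_\xi+\mathrm{PD}(\Gamma)).
\end{equation}

\begin{lemma}\label{lem:abs}
Under \eqref{eq:CGH}, the grading \eqref{eq:I} and the $\Q$-grading of $HF^+$ differ by a constant independent of $\Gamma$.
\end{lemma}

\begin{proof}
The isomorphism preserves the gradings by plane fields \cite{Ram}, and the $\Q$-grading is the normalized Gompf invariant of the plane field \cite{HR}. Trivialize $TY$, so that plane fields correspond to framed links. Up to a constant, the Gompf invariant is then the rational self-linking number of the framed link \cite[\S4]{Gom}.

The plane field of a Reeb current, or of any framed transverse link $\alpha$, is obtained by modifying $\xi$ near $\alpha$ \cite[\S3]{Hrev}. This adds to the framed link of $\xi$ a framed link which is homologous to $\alpha$ in its neighborhood. So the $\Q$-grading of $\alpha$, minus that of $\emptyset$, satisfies \eqref{eq:add}. Its difference from $I(\alpha)$ is therefore additive under disjoint union, and by \cite[\S3]{Hrev} it depends only on $[\alpha]$. A homomorphism $H_1(Y)\to\Q$ is zero.
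\end{proof}

\section{Estimates from sutured ECH}\label{s:sutured}

In this section we bound the supports of the groups $G_{n,x}$, first at limiting slopes and then in general.

\subsection{Limiting slopes}

Let $\sigma$ be $\infty$ or an integer greater than $\phi_*$. Fix $L$. The groups $G_{n,x}(\Phi,\Psi)$ with $n+Mx\le L$ are independent of $\Phi$ and $\Psi$, once $\Phi<\sigma$ is close enough to $\sigma$ and $\Psi$ is large enough. Indeed, we can raise the rotation numbers further inside walls of slopes $\Phi$ and $\Psi$. The new orbits have weight greater than $L$, and by Lemma~\ref{lem:wall} the relevant curves miss the walls. Denote the stable groups by $G^\sigma_{n,x}$. Here $x\in\Z$.

\begin{proposition}\label{prop:limit}
There is a constant $\Lambda_\sigma\ge0$ such that if $G^\sigma_{n,x}$ is nonzero in degree $d$, then $n\ge-\Lambda_\sigma$ and
\[
d\ge n+x-\Lambda_\sigma\quad\text{if }\sigma=\infty,\qquad d\ge\frac{n^2}{2\sigma}-\Lambda_\sigma\quad\text{if }\sigma<\infty.
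\]
\end{proposition}

\begin{proof}
\emph{Step 1: a sutured manifold.} The following is a variant of the construction in \cite[\S10]{CGH0}. Near $\partial W_b$, consider the circle action $\partial_y$ with orbits of type $(0,1)$ if $\sigma=\infty$, and of type $(1,\sigma)$ otherwise. On a collar $r_0\le r\le r_1$, with $r$ increasing into $W_b$, we can write $\lambda_*=H(r)(dy+r\,d\varphi)$. Changing $y$ by a multiple of $\varphi$ makes $r_0>0$. The function $H$ is positive, and it is decreasing because $\phi_*<\sigma$.

Let $\Sigma=[-1,1]_z\times[-1,p_1]_p$ with $p_1>H(r_0)$, and consider the product sutured manifold $(S^1\times\Sigma,\ dz+p\,dy)$. On $\{p>0\}$ its contact structure is the kernel of $dy+dz/p$, and $d(dz/p)$ has infinite area. So the solid torus $(\{r\le r_1\},\ dy+r\,d\varphi)$ embeds there equivariantly. Remove $\{r<r_0\}$ and glue the remainder to $E$. Do the same at $u$, using the meridional circle action. We obtain a balanced sutured contact manifold $X$, diffeomorphic to $E$.

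On each added part we use a contact form $H(dy+dz/p)$. Here $H$ extends the given function from a neighborhood of $r=r_0$ and has a single critical point, which is a saddle. Near $\partial\Sigma$ it is an increasing function of $p$, and it equals $p$ near $\{p\le0\}$ and $\{p=p_1\}$. The Reeb field projects to a multiple of the Hamiltonian field of $H$. The closed regular level curves of $H$ fill the annulus between the hole and the separatrix, and all other regular level curves run from $z=-1$ to $z=1$. So the Reeb orbits in the added parts are hyperbolic orbits $h_b,h_u$ over the saddles, together with orbits over these annuli.

Given $L$, let $H$ decrease very slowly from the middle of the collar to the separatrix. In this way we obtain walls of slopes $\Phi$ and $\Psi$ in the stable range, beyond which every embedded orbit except $h_b$ and $h_u$ has weight greater than $L$. This remains true after a small perturbation to a nondegenerate form.

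\emph{Step 2: a recursion.} Sutured ECH, with its splitting over $H_1(X)$, is independent of the contact form \cite[Thm.~10.2.2]{CGH0}. It is finite dimensional, since it is isomorphic to sutured Floer homology \cite{CGHs}. Hence it vanishes outside a finite set $\mathcal S$ of classes $A=(n,x)$, which does not depend on $L$.

Let $A\notin\mathcal S$, and take $L\ge w(A)$. Filter the sutured complex in class $A$ by the two walls. The primitive of $\chi\,d\lambda$ which vanishes on $E$ equals $\Phi\,dt-d\vartheta$ beyond the wall, so it is negative on $h_b$. The same holds for $h_u$. Thus $G^\sigma_A$ is the homology of a quotient, and the pieces of the corresponding subcomplex have homology
\[
h_b\,G^\sigma_{A-[h_b]},\qquad h_u\,G^\sigma_{A-[h_u]},\qquad h_bh_u\,G^\sigma_{A-[h_b]-[h_u]}.
\]
The whole complex is acyclic. So if $G^\sigma_A$ is nonzero in degree $d$, one of these three groups is nonzero in degree $d-1$.

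The orbits $h_b$ and $h_u$ are isotopic to curves on $\partial E$ through orbits of the circle actions, and they have $CZ=0$ in the invariant framing. So their indices are given by \eqref{eq:add} and \eqref{eq:type}. Multiplication by a meridional orbit raises the index by $1$. Multiplying $\beta$ by an orbit of type $(1,\sigma)$ raises it by $2\sigma-\slk+2n(\beta)$.

We conclude that $G^\sigma_{n',x'}$ is nonzero in degree $d'$ for some $(n',x')$ of smaller weight, where $n'\le n$ and
\[
d-d'\ge(n+x)-(n'+x')\quad\text{if }\sigma=\infty,\qquad d-d'\ge q(n)-q(n')\quad\text{if }\sigma<\infty.
\]
Here $q(n)=n(n+\sigma+1-\slk)/\sigma$, so that $q(n)-q(n-\sigma)=2n+1-\slk$. Weights are nonnegative integers, so iteration ends in $\mathcal S$. The finitely many groups indexed by $\mathcal S$ are finite dimensional, and the bounds follow.
\end{proof}

\subsection{Arbitrary positive slopes}

From now on fix an irrational $\psi>\nu$. Write $G_{n,x}(\phi)=G_{n,x}(\phi,\psi)$ and $\Lambda=\Lambda_\infty$.

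\begin{proposition}\label{prop:est}
Let $\phi>0$ be irrational, and suppose that $G_{n,x}(\phi)$ is nonzero in degree $d$. Then:
\begin{enumerate}
\item[(i)] $n\ge-\Lambda$;
\item[(ii)] $d\ge n+x-\Lambda$, provided that $\phi\ge2\Lambda+\nu+|\slk|+1$;
\item[(iii)] $d\ge\epsilon n^2-\Lambda'$, for positive constants $\epsilon,\Lambda'$ which depend on $\phi$ but not on $n$ or $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\sigma>\max(\phi,\phi_*)$ as above. By Lemma~\ref{lem:inv} we may choose the contact form. Moving into $W_b$, let the slope rise to a wall of slope $\Phi$ and then fall monotonically to $\phi$. In $W_u$, let it rise to a wall of slope $\Psi$ and then fall to $\psi$. Choose $\Phi$ and $\Psi$ in the stable range for weight $n+Mx$, and perturb as in Lemma~\ref{lem:toric} up to that weight.

By $(*)$, some group $G^\sigma_{n_1,x_1}$ is nonzero in a degree $d_1$, and there are generators $\gamma_b,\gamma_u$ inside the two walls, such that
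\begin{gather*}
n=n_1+a+\nu c',\qquad x=x_1+\nu c+a',\\
d=d_1+I(\gamma_b)+I(\gamma_u)+2cn_1+2c'x_1+2\nu cc'.
\end{gather*}
Here $c,c'$ are the winding numbers of $\gamma_b,\gamma_u$, while $a=\F_b(\gamma_b)\ge\phi c$ and $a'=\F_u(\gamma_u)\ge\psi c'$. Since $x_1\ge0$ and $u$ has self-linking number $-1$, Lemma~\ref{lem:toric} gives
\[
d\ge d_1+a+a'+c\,(a-\slk-1-2\Lambda_\sigma)+a'c'.
\]

Take $\sigma=\infty$. Then $n\ge n_1\ge-\Lambda$, which is (i). Also
\[
d-n-x\ge-\Lambda+c\,(a-\slk-1-2\Lambda-\nu)+c'(a'-\nu).
\]
We have $a\ge\phi$ if $c>0$, and $a'\ge\psi$ if $c'>0$, so (ii) follows.

Now take $\sigma$ finite. Then $a/\sigma\le c\le a/\phi$, so
\[
d\ge\frac{n_1^2}{2\sigma}+\frac{a^2}{\sigma}+\psi c'^2-\frac{|\slk|+1+2\Lambda_\sigma}{\phi}\,a-\Lambda_\sigma.
\]
Since $n=n_1+a+\nu c'$, this gives (iii).
\end{proof}

\section{Computation for large rotation numbers}\label{s:large}

This section is devoted to the following result.

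\begin{theorem}\label{thm:large}
Let $b$ be a transverse knot, let $K,D\in\Z$, and put $s=\frac{\slk-1}{2}-K$. For all sufficiently large irrational $\phi$,
\[
ECH_d^{\F_b\le K}(S^3,\xi_{std},b,\phi)\cong\K_d(b,s)\qquad\text{for }d\le D,
\]
and $\zeta_k$ is in the image of the filtered homology exactly when $k<V_s$.
\end{theorem}

Let $C$ be the ECH complex of an adapted form with rotation numbers $\phi$ and $\psi$, and let $Q=C/C^{\F_b\le K}$. We compare $Q$ with the complex of a surgery on $b$.

\subsection{The surgered manifold}

After scaling, $\lambda=(1-\phi\rho)\,dt+\rho\,d\vartheta$ near $b$. Let $N>\phi$ be an odd integer. Remove $b$, extend this formula down to $\rho_N=-1/(N-\phi)$, and collapse the circles of type $(1,N)$ at $\rho=\rho_N$, on which $\lambda$ vanishes. This is transverse surgery, as in \cite{Gay}. It gives a contact form on $Y_N=S^3_N(b)$ with one new embedded orbit, the core $b'$. This orbit is parallel to $-\mu$, where $\mu$ is the meridian of $b$, and it has rotation number $1/(N-\phi)$ in the framing by the tori.

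A generator $\alpha b'^j$ has class $(n-j)\mu\in H_1(Y_N)=\Z/N$, where $n=n(\alpha)$. Let $C_N$ be the ECH complex in the class $(K+1)\mu$. We label its generators by pairs $(\alpha,m)$, where
\[
m\in\Z,\qquad j=n-K-1+Nm\ge0.
\]
We also write $(\alpha,m)$ for the generator $b^m\alpha$ of $C$.

The radial section vanishes along $Z_0\cup b'$, which has class $-(\slk+1)\mu$. So the spin-c structure corresponding to $C_N$ has $c_1$ dual to $(2K+1-\slk)\mu=-2s\mu$. Since $N$ is odd, its standard label in $\Z/N$ is $\pm s$.

Linking numbers of curves in the complement of $b$ change under surgery by $-\ell(\cdot,b)\ell(\cdot,b)/N$. Substituting this into \eqref{eq:I}, with $e=n-j$, we find that the index in $Y_N$ is
\[
I(\alpha)-e-\frac{e(e-\slk-1)}{N}+2\sum_{i=1}^j\Big\lfloor\frac{i}{N-\phi}\Big\rfloor,
\]
where $I(\alpha)$ is computed in $S^3$. Now $e=\frac{\slk+1}{2}-s-Nm$. So, up to a constant independent of $K$, this index equals $\deg(\alpha,m)-s^2/N+s$, where
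\begin{equation}\label{eq:deg}
\deg(\alpha,m):=I(\alpha)-Nm(m-1)-2ms+2\sum_{i=1}^j\Big\lfloor\frac{i}{N-\phi}\Big\rfloor.
\end{equation}
We grade $C_N$ by $\deg$.

A 2-chain in $Y_N$ from $(\alpha,m)$ to $(\beta,m')$ meets a wall around $b'$ in curves of total winding number $m'-m$. Its outer part can therefore be completed to a chain in $S^3$ from $\alpha+mb$ to $\beta+m'b$. Hence, by the proof of Lemma~\ref{lem:wall}, both $C$ and $C_N$ are filtered by $n+m\phi$ and by $x+m\nu$. In both, the pieces are shifted copies of the complexes defining $G_{n,x}(\phi)$. Put
\[
\F_{tot}(\alpha,m)=w(\alpha)+m(\phi+M\nu).
\]
This filtration is proper on $C$. For a generator of $C_N$ with $m<0$ we have $N|m|\le n-K-1$ and $n\le w$. So if $N\ge2(\phi+M\nu)$, then
\begin{equation}\label{eq:neg}
\F_{tot}(\alpha,m)\ge\tfrac12(w(\alpha)+K+1)\ge\tfrac12N+K+1\qquad(m<0).
\end{equation}
Thus $\F_{tot}$ is proper on $C_N$ as well.

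\subsection{Discarding generators of large weight}

\begin{lemma}\label{lem:high}
Given $D$, choose $L$ large, then $\phi$ large, then $N$ large. Then no piece of $C$ or $C_N$ with $\F_{tot}>L$ has homology in a degree at most $D+2$.
\end{lemma}

\begin{proof}
Consider a piece with parameters $(n,x,m)$, and suppose that $G_{n,x}(\phi)$ is nonzero in degree $d$. By Proposition~\ref{prop:est}, $n\ge-\Lambda$ and $d\ge n+x-\Lambda\ge-2\Lambda$.

If $m=0$, the degree in either complex is at least $d$. Since $n+Mx>L$, we have $d>L/M-2\Lambda$, which is large.

If $m\ge1$, the degree in either complex is at least
\[
d+m\big(2n-\slk-1+(m+1)\phi\big).
\]
For $C$ this follows from \eqref{eq:add} and \eqref{eq:bm}. For $C_N$ it follows from \eqref{eq:deg}, because the sum there is at least $\sum_{k=1}^m(j-k(N-\phi))$. This bound is large when $\phi$ is large.

If $m<0$, then $n\ge N+K+1$. By \eqref{eq:deg} and Proposition~\ref{prop:est}(iii), the degree is at least
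\[
\epsilon n^2-\Lambda'-\frac{2(n-K-1)^2+2|s|(n-K-1)}{N}.
\]
As $\epsilon$ and $\Lambda'$ do not depend on $N$, this is large when $N$ is large.
\end{proof}

\subsection{Identifying the holomorphic curves}

\begin{lemma}\label{lem:same}
If $\phi>L>K$ and $N$ is large, then for suitable generic almost complex structures, $Q^{\F_{tot}\le L}$ and $C_N^{\F_{tot}\le L}$ are isomorphic as graded complexes with $U$ maps.
\end{lemma}

\begin{proof}
By \eqref{eq:neg}, the generators of both complexes are the pairs $(\alpha,0)$ with $n(\alpha)>K$ and $w(\alpha)\le L$. They have $j\le L-K$. Assume $N-\phi>2(L-K)$. Then $\deg(\alpha,0)=I(\alpha)$.

Choose $\rho_1>0$ in the interior of the region of constant slope $\phi$, and let $\varsigma$ be the symplectization coordinate. On $\rho\le\rho_1$ define $J$ by
\[
J\partial_\varsigma=R,\qquad J(p(\rho)\partial_\rho)=\partial_\vartheta-\rho R.
\]
For $S^3$ take $p=4\pi\rho$. For $Y_N$ take $p$ positive on $(\rho_N,\rho_1]$, equal to $4\pi\rho$ near $\rho_1$, and equal to $4\pi(\rho-\rho_N)/(N-\phi)$ near $\rho_N$. These choices make $J$ smooth along the cores. Outside $\rho\le\rho_1$ use the same $J$ on both manifolds, generic for both. Put the base point for $U$ in a wall of slope $\phi$ in this common part.

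In either manifold set
\[
\sigma_1=\varsigma-\int_{\rho_1}^{\rho}\frac{\rho\,d\rho}{p},\qquad\sigma_2=\int_{\rho_1}^{\rho}\frac{d\rho}{p},\qquad z_1=e^{2\pi(\sigma_1+it)},\qquad z_2=e^{2\pi(\sigma_2+\phi\sigma_1+i\vartheta)}.
\]
Then $J\partial_{\sigma_1}=\partial_t+\phi\partial_\vartheta$ and $J\partial_{\sigma_2}=\partial_\vartheta$. So $(z_1,z_2)$ is a biholomorphism from the region $\rho\le\rho_1$, minus the core cylinder, onto $\{0<|z_2|\le|z_1|^\phi\}$. We obtain a biholomorphism
\begin{equation}\label{eq:bihol}
\R\times(S^3\setminus b)\cong\R\times(Y_N\setminus b')
\end{equation}
which commutes with translation and is the identity on the common part. In $\R\times S^3$, the functions $(z_1,z_2)$ extend to coordinates in which $\R\times b=\{z_2=0\}$. In $\R\times Y_N$, the functions $(z_1^N/z_2,\,z_1)$ extend to coordinates in which $\R\times b'=\{z_1=0\}$, and $\log|z_1^N/z_2|=2\pi(N-\phi)\varsigma+O(1)$.

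Take a current in $\R\times S^3$ from $\alpha$ to $\beta$. Under \eqref{eq:bihol}, an intersection of order $k$ with $\R\times b$ becomes a positive end at $b'^k$. These orders sum to $n(\alpha)-n(\beta)$. Adding $\R\times b'$ with multiplicity $n(\beta)-K-1$ gives a current from $(\alpha,0)$ to $(\beta,0)$.

Conversely, take a current in $\R\times Y_N$ from $(\alpha,0)$ to $(\beta,0)$, and delete $\R\times b'$. Consider the punctures which approach $b'$, whether they are ends or intersection points. At each of them $z_1^N/z_2$ is meromorphic and $|z_1|^{N-\phi}\le|z_1^N/z_2|$. So $z_1$ and $z_2$ are meromorphic, of some orders $k_1,k_2$ with $k_2-\phi k_1>0$. The signed multiplicity of the end at $b'$ is $k_2-Nk_1$, so $|k_2-Nk_1|\le L-K$.

Both $\sum k_2$ and $\sum(k_2-Nk_1)$ equal $n(\alpha)-n(\beta)$. Hence $\sum k_1=0$, and the positive numbers $k_2-\phi k_1$ have sum at most $L-K$. At each puncture we therefore have $(N-\phi)|k_1|\le2(L-K)$, which forces $k_1=0$. So the puncture is a removable singularity in $\R\times S^3$.

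Thus \eqref{eq:bihol} gives a bijection of holomorphic currents. Since the gradings agree, so do the differentials and the $U$ maps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
We may enlarge $D$. By $(*)$ and Lemmas \ref{lem:high} and \ref{lem:same}, there is a $U$-equivariant isomorphism $H_d(Q)\cong H_d(C_N)$ for $d\le D+1$.

The large surgery formula \cite{OS04,Ras} identifies $HF^+(Y_N,\pm s)$ with $H_*(A_s^+)$, with degrees raised by $s^2/N-s+(N-1)/4$. Reversing orientation negates the lowest degree of the tower, and moves the reduced part in degree $i$ to degree $-i-1$. By Lemma~\ref{lem:abs} and the definition of $\deg$, there is thus a constant $\delta$, independent of $K$, such that
\begin{equation}\label{eq:Q}
H_{d+\delta}(C_N)\cong(\T_{2V_s})_d\oplus(A_s^{red})_{-d-1}.
\end{equation}
To find $\delta$, choose $L,\phi,N$ so that they also work for a second level $K_0<-\Lambda$ with $\frac{\slk-1}{2}-K_0\ge g$. By $(*)$ and Proposition~\ref{prop:est}(i), the complex $C^{\F_b\le K_0}$ is acyclic. So the quotient at this level has homology $\T_0$, and $\delta=0$.

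We claim that $\zeta_k$ is nonzero in $H_*(Q)$ if $k>K+\Lambda$ and $2k\le D+1$. Otherwise, by Lemma~\ref{lem:high}, it is represented by a cycle with $\F_b\le K$ and $\F_{tot}\le L$. On such generators $\F_b$ is an integer, and $U$ strictly lowers it because the base point lies in a wall. So $\zeta_0=U^k\zeta_k$ is represented in $C^{\F_b\le K-k}$. That complex is acyclic, which is a contradiction.

Take $D$ so large that the claim applies in a degree above the reduced part of \eqref{eq:Q}. By $U$-equivariance, $H_*(C)\to H_*(Q)$ then has image $\T_{2V_s}$ in degrees up to $D+1$, and its kernel is spanned by the $\zeta_k$ with $k<V_s$. The long exact sequence of the pair now gives, for $d\le D$,
\[
H_d(C^{\F_b\le K})\cong\langle\zeta_k:k<V_s\rangle_d\oplus(A_s^{red})_{-d-2}\cong\K_d(b,s).\qedhere
\]
\end{proof}

\section{From rotation numbers to cables}\label{s:cable}

In this section we trade the rotation number of $b$ for the slope of a cable, and we compute the knot Floer groups of that cable.

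\subsection{Cabling and the knot filtration}

Fix $K$ and $\theta>0$. Choose $m_0\ge1$ such that $m_0\theta/2>K+1+\Lambda$ and $s_{m_0}\ge g$. Suppose for now that $\theta$ is irrational. Let $\mathcal I\subset(\theta/2,\infty)$ be a compact interval, with $\theta$ in its interior, which contains no fraction of denominator at most $m_0$. Choose a reduced fraction $a/c$ in the interior of $\mathcal I$ and an integer $K'\le c(K+1)$ such that
\begin{equation}\label{eq:floors}
\Big\lfloor\frac{K'-ma}{c}\Big\rfloor=\fl{K-m\theta}\qquad\text{for }0\le m\le m_0.
\end{equation}
To achieve this, take $K'/c$ near a fixed number slightly above $K$, and take $a/c$ very near $\theta$. Let $\kappa$ be the transverse cable of $b$ of type $(c,a)$. By \eqref{eq:type} its self-linking number is $c\,\slk+(c-1)a$.

\begin{proposition}\label{prop:cable}
For every irrational $\Theta>ac$, there is a contact form in which $b$ and $\kappa$ are elliptic orbits with rotation numbers $\theta$ and $\Theta$, and which has the following property. If $C_1=C^{\F_b\le K}$ and $C_2=C^{\F_\kappa\le K'}$, then both inclusions $C_1\cap C_2\to C_i$ are quasi-isomorphisms.
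\end{proposition}

\begin{proof}
Start with a toric form on $W_b$ having a wall which bounds a solid torus $W$. In $W$, let the slope lie in the interior of $\mathcal I$, equal $\theta$ near $b$, and equal $a/c$ on some layer. Let $\kappa$ be an orbit in this layer. The flow there is a free circle action, so around $\kappa$ the form is toric of constant slope $ac$. Raise this slope slightly to create a wall around $\kappa$, and inside that wall raise it to $\Theta$. Then perturb slightly to achieve nondegeneracy.

We claim that every orbit $\gamma\subset W$ satisfies
\begin{equation}\label{eq:pos}
\F_b(\gamma)\ge\tfrac{\theta}{2}\wind(\gamma),\qquad\F_\kappa(\gamma)\ge\tfrac{c\theta}{2}\wind(\gamma),
\end{equation}
and that $\wind(\gamma)>m_0$ unless $\gamma$ covers $b$.

Outside the tube around $\kappa$ we have $d\vartheta(R)/dt(R)\in\mathcal I$, and an orbit in the tube is homotopic there to a multiple of $\kappa$. This gives the statements about $\F_b$ and $\wind$. Outside the tube, linking with $\kappa$ is computed by a closed 1-form which equals $a\,dt$ on the inner side of the layer, equals $c\,d\vartheta$ on the outer side, and is invariant under the circle action on the layer. Before the perturbations its value on $R$ is at least $c\,(\min\mathcal I)\,dt(R)$. Inside the tube, slope at least $ac$ gives $\F_\kappa(\gamma)\ge a\wind(\gamma)$ before the last perturbation. Since $\min\mathcal I>\theta/2$, the inequalities \eqref{eq:pos} survive small perturbations.

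Write a generator as $\alpha\gamma$, with $\gamma$ in $W$ and $\alpha$ outside it, and let $n=n(\alpha)$. Then $\F_b=n+\F_b(\gamma)$ and $\F_\kappa=cn+\F_\kappa(\gamma)$. Suppose that $n\ge-\Lambda$ and that the generator lies in $C_1$ or $C_2$. By \eqref{eq:pos} we have $\wind(\gamma)<m_0$, so $\gamma=b^m$ with $m<m_0$. By \eqref{eq:floors}, the generator then lies in both.

So every generator of $C_i/(C_1\cap C_2)$ has $n<-\Lambda$. Filter this quotient by $\F_u$, which is proper, and by the wall at $\partial W$. Each piece has a tensor factor computing a group $G_{n,x}$ with $n<-\Lambda$. By Proposition~\ref{prop:est}(i) and $(*)$, the quotient is acyclic.
\end{proof}

\subsection{Cabling and knot Floer homology}

The second formula below extends Wu's formula \cite{Wu} for the invariants $V_s$ of a cable. The proof follows the treatment of rational surgeries in \cite{OS11}, with the solid torus replaced by a Floer simple manifold in the sense of \cite{RR}.

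\begin{proposition}\label{prop:HF}
Let $\kappa$ be the cable of type $(c,a)$ of a knot $b$, where $c\ge2$ and $a\ge1$. For $k\in\Z$ put
\[
\hat s=k+\tfrac12(a-1)(c-1),\qquad s_m=\Big\lfloor\frac{k+ma}{c}\Big\rfloor,\qquad P_m=-(s_0+\dots+s_{m-1}).
\]
Then
\[
\K_d(\kappa,\hat s)\cong\bigoplus_{m=0}^{c-1}\K_{d-2P_m}(b,s_m),\qquad V_{\hat s}(\kappa)=\max_{0\le m<c}\big(P_m+V_{s_m}(b)\big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a Floer simple knot.} Let $N=ac+r$ be large, odd, and prime to $c$. Let $W_N$ be the result of $N$-surgery on $\kappa$ inside a solid torus $W$ around $b$. It is Seifert fibered over the disk, with exceptional fibers of orders $c$ and $r$ \cite[\S7]{Gor}. We have $H_1(W_N)=\Z$. The meridian of $\kappa$ has class $c$, the meridian $\mu$ of $b$ has class $c^2$, and the longitude of $b$ has class $-N$.

Fill $W_N$ along $\mu$ to obtain a manifold $Y'$ with $|H_1(Y')|=c^2$, and let $o$ be the core of the filling. Then $\widehat{HFK}(Y',o)$ is the sutured Floer homology of $W_N$ with two sutures parallel to $\mu$. With these sutures $W$ is irreducible and not taut, so its sutured Floer homology vanishes \cite[Prop.~9.18]{Ju}. By the surgery exact triangle for $\kappa$ \cite{GW}, the dimension of $SFH(W_N)$ is therefore the same for all integers $N$. For $N=ac+1$ the manifold $W_N$ is a solid torus, around which the sutures wind $c^2$ times. So this dimension is $c^2$.

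Thus $Y'$ is an L-space and $o$ has one generator in each spin-c structure. In the language of \cite[\S5]{OS11}, it is a $U$-knot. By \cite{FJR}, the Euler characteristic of $\widehat{HFK}(Y',o)$ is $1-[\mu]$ times the torsion of $W_N$, namely
\[
(1-z^{c^2})\,\frac{1-z^{cr}}{(1-z^c)(1-z^r)}=\sum_{0\le i,j<c}z^{ic+jr}.
\]
We identify relative spin-c structures with $\Z$ so that the generators lie at these exponents.

\emph{Step 2: the mapping cone.} The manifold $S^3_N(\kappa)$ is obtained by gluing the exteriors of $b$ and $o$ with meridians matched. It is therefore a Morse surgery on $b\#o\subset Y'$, and the framing curve has class $N$. By \cite[Cor.~5.3]{OS11}, the complex $A^+$ of $b\#o$ in the structure $ic+jr$, where $i\in\Z$ and $0\le j<c$, is $A^+_{\fl{i/c}}(b)$. By \cite[Thm.~6.1]{OS11}, the group $HF^+$ of the surgery in the class of $kc$ is the homology of the mapping cone of $v+h$ on the terms indexed by
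\[
kc+mN=(k+ma)c+mr,\qquad m\in\Z.
\]
For $0\le m<c$ the term is $A^+_{s_m}(b)$. Since $r$ is large, the subscript is at least $g$ for $m\ge c$ and at most $-g$ for $m<0$, so those terms cancel. The homology is thus the kernel $\mathbb X$ of the surjection
\[
v+h:\ \bigoplus_{m=0}^{c-1}H_*(A^+_{s_m})\longrightarrow\bigoplus_{m=1}^{c-1}\T_0,
\]
where $v$ preserves $m$ and $h$ raises it by one.

Conjugation of spin-c structures is induced by the reflection of $\Z$ which preserves the support of $\widehat{HFK}$. This reflection is $y\mapsto(c-1)(c+r)-y$, and modulo $N$ it sends $kc$ to $(-k-(a-1)(c-1))c$. So our structure differs from the self-conjugate one by $\hat s$ meridians of $\kappa$. The large surgery formula gives $H_*(A^+_{\hat s}(\kappa))\cong\mathbb X$ as relatively graded modules.

\emph{Step 3: gradings.} Lower the degrees of the $m$th summands by $2P_m$, so that $v+h$ preserves degree. The tower of $\mathbb X$ then has lowest degree $-2\max_m(P_m+V_{s_m})$. The map $v_{s_0}:\mathbb X\to\T_0$ has degree zero. Since each $v_{s_m}$ is onto, this map is onto, and its kernel is isomorphic as a graded vector space to the shifted sum $\bigoplus_m\ker v_{s_m}$.

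It remains to show that the isomorphism of Step 2 has degree zero. Its degree is an even number $2\delta$, because both towers lie in even degrees. The Euler characteristics of $\ker v_{\hat s}(\kappa)$ and $\bigoplus_m\ker v_{s_m}(b)$ then differ by $\pm\delta$. Multiply each of them by $z^{-k}$ and sum over $k$. By \eqref{eq:chi} and $\Delta_\kappa(z)=\Delta_b(z^c)\Delta_{T(c,a)}(z)$, both sums equal
\[
\frac{z\,(1-z^{ac})\,\Delta_b(z^c)}{(1-z)(1-z^a)(1-z^c)}.
\]
Hence $\delta=0$.
\end{proof}

\section{Spectral invariants of ECH}\label{s:spectral}

\subsection{Knot filtered ECH}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $\theta$ be irrational, and choose $m_0,a,c,K'$ as in \S\ref{s:cable}. For all irrational $\Theta>ac$, Proposition~\ref{prop:cable} gives an isomorphism
\[
ECH_*^{\F_b\le K}(S^3,\xi_{std},b,\theta)\cong ECH_*^{\F_\kappa\le K'}(S^3,\xi_{std},\kappa,\Theta)
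\]
which commutes with the maps to $ECH_*(S^3)$. Since $\Theta$ may be arbitrarily large, Theorem~\ref{thm:large} identifies the left side in every degree with $\K_*(\kappa,\hat s)$, where
\[
\hat s=\tfrac12\big(c\,\slk+(c-1)a-1\big)-K'.
\]
It also shows that the image in $ECH_*(S^3)$ is spanned by the first $V_{\hat s}(\kappa)$ generators.

Apply Proposition~\ref{prop:HF} with $k=c\,\frac{\slk-1}{2}+c-1-K'$, which gives this value of $\hat s$. We have
\[
\Big\lfloor\frac{k+ma}{c}\Big\rfloor=\frac{\slk-1}{2}-\Big\lfloor\frac{K'-ma}{c}\Big\rfloor.
\]
By \eqref{eq:floors}, this equals the number $s_m$ of the theorem for $m\le m_0$. For $m\ge m_0$ both sequences are at least $g$, so later terms affect neither the direct sum nor the maximum. This proves the formula for the groups and for their image. The maximum is right continuous in $K$, so the statement about $\cl_k$ follows.

Now let $\theta$ be rational. By the convention of \S\ref{ss:overview} we may assume $K\notin\Z+\theta\Z$. Let $\theta'>\theta''>\theta$ be irrational and close to $\theta$. All three numbers give the same $s_m$ for $m\le m_0$, and one interval $\mathcal I$ as in \S\ref{s:cable} contains both $\theta'$ and $\theta''$ in its interior. So Proposition~\ref{prop:cable} applies to $\theta'$ and $\theta''$ with the same $\kappa$, $K'$ and $\Theta$, using forms which differ only near $b$.

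Choose the cobordism between these forms so that $\R\times b$ and $\R\times\kappa$ are holomorphic. Its chain maps preserve $\F_\kappa$, and they preserve $\F_b$ because $\theta'>\theta''$ \cite[\S7.4]{NW1}. They induce an isomorphism on $H_*(C_2)$, by the proof of \cite[Thm.~5.3]{HuMAC}. Hence they do so on $H_*(C_1\cap C_2)$ and on $H_*(C_1)$. The direct system which defines the group at $\theta$ is therefore eventually constant, and the theorem follows from the irrational case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
For an L-space knot $A_s^{red}=0$. The set $S$ contains $0$ and omits exactly $g$ positive integers, of which the largest is $2g-1$ \cite{OS05}. By \eqref{eq:chi}, $V_s=\#(S\cap[0,g-1-s])$. Since $s_m=g-1-\fl{K-m\theta}$, we get $V_{s_m}=\#(S\cap[0,K-m\theta])$. The $m$th summand in Theorem~\ref{thm:main} has one generator in each degree $2k$ with $P_m\le k<P_m+V_{s_m}$. This is the first formula.

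Let $\theta\ge2g-1$. If the summand $m+1$ is nonzero, then $K-m\theta\ge2g-1$, so $V_{s_m}=-s_m=P_{m+1}-P_m$. The nonempty ranges of $k$ are thus consecutive, starting at $0$. Their total length is $\#\{(j,m)\in S\times\Z_{\ge0}:j+m\theta\le K\}$, which gives the second formula.

If $\theta<2g-1$, take $K$ with $\max(\theta,2g-2)\le K<2g-1$. Then $V_{s_0}=g$, $P_1=g-1$ and $V_{s_1}\ge1$. So both $m=0$ and $m=1$ contribute in degree $2g-2$.
\end{proof}

\subsection{The linking spectrum}

\begin{proof}[Proof of Corollary \ref{cor:spectrum}]
The sequence $s_m$ is nondecreasing. While $s_m\le0$, we have $P_m+V_{s_m}=P_{m+1}+V_{|s_m|}$, and both terms on the right are nondecreasing in $m$. Once $s_m\ge0$, both $P_m$ and $V_{s_m}$ are nonincreasing. Hence
\[
\max_m\,(P_m+V_{s_m})=\sum_m\max(-s_m,0)+\max_mV_{|s_m|}.
\]
The sum on the right counts the pairs $(j,m)\in\Z_{\ge0}^2$ with $j+m\theta\le K-\frac{\slk+1}{2}$. Together with Theorem~\ref{thm:main}, this proves the formula. The inequalities follow from $0\le V_{|s|}\le V_0$.
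\end{proof}

\end{document}
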